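\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=black]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\Fm}{\mathfrak{m}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\title[A linear algebra proof of the Brian\c{c}on--Iarrobino Conjecture]
{A linear algebra proof of the Brian\c{c}on--Iarrobino Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

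\begin{abstract}
We give a short proof of the Mackenzie--Rezaee bound for the tangent spaces of
$\Hilb^l(\BA^3)$, and hence of the Brian\c{c}on--Iarrobino Conjecture in three
dimensions. The tangent space at $[I]$ has dimension at most $l+2\dim C$, where
$C$ is the centralizer of the operators $y$ and $z$ on $\BC[x,y,z]/I$, and
$\dim C$ can be estimated in a few lines. In a final section, the same method
proves the conjecture in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1978, Brian\c{c}on and Iarrobino \cite{BI} conjectured that a power $\Fm^k$
of the maximal ideal has the largest tangent space among all points of its
Hilbert scheme $\Hilb^l(\BA^N)$. Mackenzie and Rezaee \cite{MR} proved this for
$N=3$. In this article, we deduce all of their main results from elementary
facts about commuting matrices.

\subsection{History and relevant work}
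In the 1960s, Fogarty \cite{Fogarty} proved that $\Hilb^l(\BA^2)$ is smooth. Two
elementary proofs of this fact are relevant here. Haiman's \cite{Haiman} counts
tangent vectors at a monomial ideal by means of arrows on its staircase. The one
in Nakajima's lectures \cite[Chapter~1]{Nakajima} applies the trace pairing to a
pair of commuting matrices.

Previous work on the conjecture follows the first route. Ramkumar and Sammartano
\cite{RamSam} described tangent vectors by bounded components of shifted
staircases, cut the ideal into planar slices, and obtained the case $N=3$ up to
a factor of $4/3$. In 2025, Mackenzie and Rezaee \cite{MR} removed this factor.
They constructed two bijections for each pair of slices and subtracted two
correction terms, which count \emph{ghost vectors} and \emph{zero vectors}. In
2026, Rezaee and Saberi \cite{RezSab} gave a second proof by a finer count of
components. They also established the necessary condition for maximal
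singularity proposed in \cite[Conjecture~B]{Rezaee} for several families of
colengths. To our knowledge, the conjecture has remained open for $N\geq4$.

We follow the second route. The passage to commuting matrices and the trace
computation are classical (see \cite{Nakajima} and \cite[Section~3]{JS}), and
our use of Borel-fixedness in Lemma~\ref{lem:C} is essentially that of
\cite[Lemma~3.1 and Corollary~3.2]{MR}. The new observation is that forgetting
one matrix of a commuting triple gives an inequality, Lemma~\ref{lem:forget},
which is sharp at $\Fm^k$. This replaces the enumeration of components and
produces both correction terms at once. From the literature we use only the
standard description of the tangent space and the standard degeneration to
Borel-fixed ideals. Everything else is proved below.

\subsection{Basic definitions}
Let $R=\BC[x_1,\dots,x_N]$ and $\Fm=(x_1,\dots,x_N)$. For $N=3$, we call the
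variables $x,y,z$. An ideal $I$ of colength $l=\dim R/I$ gives a point $[I]$ of
$\Hilb^l(\BA^N)$. The tangent space there is $\Hom_R(I,R/I)$, and we write
$T(I)$ for its dimension.

\begin{definition}[Borel-fixedness]
A monomial ideal $I$ is \emph{Borel-fixed} if $ux_j\in I$ implies $ux_i\in I$
for all monomials $u$ and all $i<j$. Its \emph{smallest pure exponent} $m_1$ is
the least integer with $x_1^{m_1}\in I$.
\end{definition}

\subsection{Main results}
The next four statements are the main results of \cite{MR}. Their new proofs are
in Section~\ref{sec:proof}.

\begin{thm}[Upper bound]\label{thm:bound}
Every Borel-fixed ideal $I\subset\BC[x,y,z]$ of colength $l$ and smallest pure
exponent $m_1$ satisfies
\[
T(I)\leq\psi(m_1):=(2m_1+1)l-2\binom{m_1+2}{4}.
\]
\end{thm}

\begin{thm}[Monotonicity]\label{thm:mono}
With $l$ fixed, $\psi(m)$ increases strictly on the integers $m\geq0$ with
$\binom{m+2}{3}\leq l$.
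\end{thm}

\begin{cor}[The conjecture in three dimensions]\label{cor:BI}
Every ideal $I\subset\BC[x,y,z]$ of colength $\binom{k+2}{3}$ satisfies
$T(I)\leq T(\Fm^k)=\binom{k+2}{2}\binom{k+1}{2}$.
\end{cor}

\begin{cor}[Necessary condition]\label{cor:nec}
If a Borel-fixed ideal $I$ attains equality in Corollary~\ref{cor:BI}, then
$m_1=k$ and $I=\Fm^k$.
\end{cor}

In Section~\ref{sec:higher}, which the above results do not depend on, we add a
counting argument and obtain the whole conjecture.

\begin{thm}[The conjecture in all dimensions]\label{thm:all}
Let $N\geq3$. Every ideal $I\subset R$ of colength $\binom{k+N-1}{N}$ satisfies
$T(I)\leq T(\Fm^k)$. Equality holds exactly for the translates of $\Fm^k$.
\end{thm}

\subsection{Outline of the proof}
A tangent vector at $[I]$ is a first-order deformation of the commuting
operators $x,y,z$ on $R/I$, up to conjugation. Let $C$ be the centralizer of $y$
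and $z$. The deformations of the commuting pair $(y,z)$ form a space of
dimension $l^2+\dim C$. Once one of them is chosen, the deformation of $x$ is
determined up to an element of $C$. Conjugation accounts for $l^2-l$ dimensions,
so $T(I)\leq l+2\dim C$. Finally, an element of $C$ is determined by its values
on $1,x,\dots,x^{m_1-1}$, and Borel-fixedness forces it to send $x^i$ into
$\Fm^i/I$.

\subsection*{Notation}
For an ideal $I\subset R$, we use the following symbols.
\begin{center}
\begin{tabular}{rl}
$A$: & The algebra $R/I$, of dimension $l=l(I)$.\\
$M$: & The algebra $\End_\BC(A)$, of dimension $l^2$.\\
$[\xi,\eta]$: & The commutator $\xi\eta-\eta\xi$ in $M$.\\
$C$: & For $N=3$, the centralizer $\{\phi\in M:[\phi,y]=[\phi,z]=0\}$.
\end{tabular}
\end{center}

\subsection*{Conventions}
\begin{itemize}
\item Ideals have finite colength, dimensions are over $\BC$, and $k\geq1$.
We set $\binom{a}{b}=0$ for $0\leq a<b$.
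\item A polynomial also denotes the operator of multiplication by it on $A$.
\item If $I$ is a monomial ideal, the monomials outside $I$ are called
\emph{standard}. They form a basis of $A$.
\item Sections~\ref{sec:background} and~\ref{sec:proof} hold without change over
any field of characteristic $0$.
\end{itemize}

\section{Background}\label{sec:background}
The facts collected in this section are well known, and they hold for every $N$.

\subsection{Commuting matrices}
Linearizing the equations $[x_i,x_j]=0$ gives the vector space
\[
V:=\{(\xi_1,\dots,\xi_N)\in M^N:\ [\xi_i,x_j]=[\xi_j,x_i]\text{ for all }i,j\}.
\]

\begin{lemma}\label{lem:V}
For every ideal $I$, we have $T(I)+l^2-l\leq\dim V$.
\end{lemma}

\begin{proof}
Let $W$ be the space of $\BC$-linear maps $\delta\colon R\to A$ whose
restriction to $I$ is $R$-linear. The restriction map $W\to\Hom_R(I,A)$ is onto
with kernel $M$, so $\dim W=T(I)+l^2$. For $\delta\in W$, the map
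$f\mapsto\delta(x_if)-x_i\delta(f)$ vanishes on $I$, so it defines an element
$\xi_i\in M$. The expression
\[
(\xi_ix_j+x_i\xi_j)(f)=\delta(x_ix_jf)-x_ix_j\delta(f)
\]
is symmetric in $i$ and $j$, which says that $(\xi_1,\dots,\xi_N)\in V$. The
resulting linear map $W\to V$ has kernel $\Hom_R(R,A)$, of dimension $l$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $y,z\in M$ have common centralizer $C$. The pairs $(\eta,\zeta)\in M^2$ with
$[\eta,z]=[\zeta,y]$ form a space of dimension $l^2+\dim C$.
\end{lemma}

\begin{proof}
This space is the kernel of the map $M^2\to M$,
$(\eta,\zeta)\mapsto[\eta,z]-[\zeta,y]$. The identity
\[
\tr\bigl(\phi\,([\eta,z]-[\zeta,y])\bigr)
=\tr(\eta\,[z,\phi])-\tr(\zeta\,[y,\phi])
\]
shows that the orthogonal complement of its image under the trace pairing is
$C$. Hence the map has rank $l^2-\dim C$.
\end{proof}

\subsection{Borel-fixed ideals}
If a Borel-fixed ideal $I$ contains a monomial of degree $d$, then it contains
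$x_1^d$. Thus $I\subset\Fm^{m_1}$, and comparing colengths gives
\begin{equation}\label{eq:m1}
m_1<k\qquad\text{whenever }l(I)=l(\Fm^k)\text{ and }I\neq\Fm^k.
\end{equation}

\begin{lemma}\label{lem:gin}
For every ideal $I$, there is a Borel-fixed ideal $J$ of the same colength with
$T(I)\leq T(J)$. If $I$ is $\Fm$-primary and $I\not\subset\Fm^k$, we can choose
$J\not\subset\Fm^k$.
\end{lemma}

\begin{proof}
Rescaling the variables degenerates $I$ flatly to the homogeneous ideal $I'$ of
its top-degree forms. If $I$ is $\Fm$-primary, we rescale in the opposite
direction and let $I'$ be the ideal of lowest-degree forms, so that
$I\not\subset\Fm^k$ implies $I'\not\subset\Fm^k$. The generic initial ideal $J$
of $I'$ is Borel-fixed, has the same Hilbert function as $I'$, and is a flat
limit of images of $I'$ under linear changes of coordinates
\cite[Sections~15.8--15.9]{Eisenbud}. The lemma follows because $T$ is upper
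semicontinuous and invariant under changes of coordinates.
\end{proof}

\begin{example}
Every linear map $\Fm^k/\Fm^{k+1}\to\Fm^{k-1}/\Fm^k$ induces an $R$-linear map
$\Fm^k\to R/\Fm^k$. Therefore
\begin{equation}\label{eq:lower}
T(\Fm^k)\geq\binom{k+N-1}{N-1}\binom{k+N-2}{N-1}.
\end{equation}
\end{example}

\section{The proof}\label{sec:proof}
Throughout this section, $N=3$. We first bound $T(I)$ in terms of the
centralizer, and then bound the centralizer.

\begin{lemma}\label{lem:forget}
For every ideal $I$, we have $T(I)\leq l+2\dim C$.
\end{lemma}

\begin{proof}
Consider the projection $V\to M^2$, $(\xi,\eta,\zeta)\mapsto(\eta,\zeta)$. By
Lemma~\ref{lem:pair}, its image has dimension at most $l^2+\dim C$. Its kernel
consists of the triples $(\xi,0,0)$ with $\xi\in C$. Hence
$\dim V\leq l^2+2\dim C$, and Lemma~\ref{lem:V} gives the claim.
\end{proof}

\begin{lemma}\label{lem:C}
If $I$ is Borel-fixed, then $\dim C\leq m_1l-\binom{m_1+2}{4}$.
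\end{lemma}

\begin{proof}
The elements $1,x,\dots,x^{m_1-1}$ generate $A$ over $\BC[y,z]$, so each
$\phi\in C$ is determined by its values on them. For $0\leq i<m_1$, let
$h_i\geq1$ be the least integer with $x^iz^{h_i}\in I$. Since $\phi$ commutes
with $z$, the value $\phi(x^i)$ lies in the kernel of $z^{h_i}$. Thus
\begin{equation}\label{eq:rank}
\dim C\leq\sum_{i=0}^{m_1-1}\bigl(l-\rank z^{h_i}\bigr).
\end{equation}
Let $u$ be a monomial of degree less than $i$. If $(uz)z^{h_i-1}$ were in $I$,
then replacing each variable of $uz$ by $x$ would put a divisor of
$x^iz^{h_i-1}$ in $I$, contrary to the choice of $h_i$. So the $\binom{i+2}{3}$
monomials $uz^{h_i}$ are standard, and $\rank z^{h_i}\geq\binom{i+2}{3}$.
Finally, $\sum_{i<m_1}\binom{i+2}{3}=\binom{m_1+2}{4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Substitute Lemma~\ref{lem:C} into Lemma~\ref{lem:forget}.
\end{proof}

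\begin{proof}[Proof of Theorem~\ref{thm:mono}]
If $m\geq1$ and $\binom{m+2}{3}\leq l$, then
$\psi(m)-\psi(m-1)=2l-2\binom{m+1}{3}>0$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:BI} and~\ref{cor:nec}]
For $l=\binom{k+2}{3}$, we have
\[
\psi(k)=\binom{k+2}{3}\Bigl(2k+1-\frac{k-1}{2}\Bigr)
=\binom{k+2}{2}\binom{k+1}{2}.
\]
By Theorem~\ref{thm:bound} and \eqref{eq:lower}, this number is $T(\Fm^k)$. Any
other Borel-fixed ideal $I$ of colength $l$ has $m_1<k$ by \eqref{eq:m1}, so
$T(I)\leq\psi(m_1)<\psi(k)$. Lemma~\ref{lem:gin} extends the inequality
$T(I)\leq T(\Fm^k)$ to all ideals of colength $l$.
\end{proof}

\begin{example}
Let $I=\Fm^2$, so that $l=4$. For $\phi\in C$, we may choose $\phi(1)\in A$ and
$\phi(x)\in\Fm/\Fm^2$ freely. Hence $\dim C=7$, and $l+2\dim C=18=T(\Fm^2)$.
\end{example}

\begin{remark}
The rank in \eqref{eq:rank} is the number of standard monomials divisible by
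$z^{h_i}$, which is $\sum_jt(I_j,I_i)$ in the notation of \cite{MR}. The
inequality \eqref{eq:rank} also holds with the roles of $y$ and $z$ exchanged.
Using each version once in Lemma~\ref{lem:forget} gives the bound
$T(I)\leq U_{m_1}(I)$ on which \cite{RezSab} is based.
\end{remark}

\section{Higher dimensions}\label{sec:higher}
Now let $N\geq3$, and write $z=x_N$. For $1\leq p\leq N-2$, let $C_p\subset M$ be
the centralizer of $x_{p+1},\dots,x_N$. For a monomial ideal $I$ and
$1\leq p\leq N$, let $e_p(I)$ be the number of standard monomials in
$x_1,\dots,x_p$. The two steps of Section~\ref{sec:proof} take the following
form.

\begin{lemma}\label{lem:general}
For a monomial ideal $I$, we have
\begin{align}
T(I)&\leq l+\dim C_{N-2}+\sum_{p=1}^{N-2}\dim C_p,\label{eq:TN}\\
\dim C_p&\leq\sum_{j\geq0}e_p(I:z^j)\,e_{N-1}(I:z^j).\label{eq:CN}
\end{align}
\end{lemma}

\begin{proof}
Let $V_p\subset V$ be the subspace where $\xi_{p+1}=\dots=\xi_N=0$. By
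Lemma~\ref{lem:pair}, $\dim V/V_{N-2}\leq l^2+\dim C_{N-2}$. For
$1\leq p\leq N-2$, the coordinate $\xi_p$ embeds $V_p/V_{p-1}$ into $C_p$. Since
$V_0=0$, Lemma~\ref{lem:V} gives \eqref{eq:TN}.

An element $\phi\in C_p$ is determined by its values on the standard monomials
$u$ in $x_1,\dots,x_p$. Let $h(u)$ be least with $uz^{h(u)}\in I$. Then
$\phi(u)$ lies in the kernel of $z^{h(u)}$, whose dimension is
\[
\dim A/z^{h(u)}A=\sum_{0\leq j<h(u)}e_{N-1}(I:z^j).
\]
Exactly $e_p(I:z^j)$ of the monomials $u$ have $h(u)>j$, so summing over $u$
gives \eqref{eq:CN}.
\end{proof}

It remains to bound the right side of \eqref{eq:CN} in terms of $l$. For
$p\geq1$ and an integer $d\geq0$, let $s_p(d)=\binom{d+p-1}{p}$ be the number of
monomials of degree less than $d$ in $p$ variables. We extend $s_p$ by linear
interpolation to an increasing bijection of $[0,\infty)$. Pascal's rule gives
\begin{equation}\label{eq:pascal}
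s_p(t)-s_p(t-1)=s_{p-1}(t)\qquad(p\geq2,\ t\geq1).
\end{equation}
The next lemma is a weak form of Green's hyperplane restriction theorem
\cite{Green}, summed over all degrees. We prove it directly, by the double count
familiar from the local LYM inequality.

\begin{lemma}\label{lem:green}
If $I$ is Borel-fixed and $l(I)=s_N(t)$, then $e_p(I)\leq s_p(t)$ for
$1\leq p\leq N$.
\end{lemma}

\begin{proof}
The case $p=N$ is the hypothesis. We assume the claim for some $p\geq2$ and
prove it for $p-1$. Let $F_d$ be the set of standard monomials of degree $d$ in
$x_1,\dots,x_p$, and let $G_d$ be the set of their monomial divisors of degree
$d-1$. Writing $u_i$ for the exponent of $x_i$ in $u$, we have
\[
d\,|F_d|=\sum_{u\in F_d}\sum_{i=1}^pu_i
\leq\sum_{w\in G_d}\sum_{i=1}^p(w_i+1)=(d+p-1)\,|G_d|,
\]
because each nonzero term $u_i$ reappears on the right for $w=u/x_i$.
Borel-fixedness gives $x_pG_d\subset F_d$. Hence at most $\rho_d|F_d|$ members
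of $F_d$ are free of $x_p$, where $\rho_d=(p-1)/(d+p-1)$. Therefore
\[
e_{p-1}(I)\leq\sum_d\rho_d|F_d|,\qquad
|F_d|\leq s_p(d+1)-s_p(d),\qquad \sum_d|F_d|\leq s_p(t).
\]
Regard the $|F_d|$ as nonnegative real variables subject to the last two
constraints. Since $\rho_d$ is positive and decreasing, $\sum_d\rho_d|F_d|$ is
largest when the degrees below $\lfloor t\rfloor$ are full and the fraction
$t-\lfloor t\rfloor$ of degree $\lfloor t\rfloor$ is filled. Its value is then
$s_{p-1}(t)$, because $\rho_d$ is the proportion of monomials free of $x_p$
among all monomials of degree $d$ in $x_1,\dots,x_p$.
\end{proof}

For integers $d\geq1$, put $\Lambda_d=(s_N(d-1),s_N(d)]$, an interval of length
$s_{N-1}(d)$. Let $g_p$ be the nondecreasing step function on $(0,\infty)$ with
value $s_p(d)$ on $\Lambda_d$.

\begin{lemma}\label{lem:integral}
If $I$ is Borel-fixed and $1\leq p\leq N-2$, then $\dim C_p\leq\int_0^lg_p$. The
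inequality is strict if $p=1$, $l=s_N(k)$ and $I\neq\Fm^k$.
\end{lemma}

\begin{proof}
Let $J$ be a proper Borel-fixed ideal. Write $l(J)=s_N(t)$ and $t=q+\theta$,
where $q\geq1$ is an integer and $0\leq\theta<1$. By \eqref{eq:pascal}, the
interval $(s_N(t-1),s_N(t)]$ has length $s_{N-1}(t)$. On it, $g_p$ equals
$s_p(q+1)$ along a final piece of length
$\theta s_{N-1}(q+1)\geq\theta s_{N-1}(t)$, and equals $s_p(q)$ elsewhere. So
the mean of $g_p$ on this interval is at least
$(1-\theta)s_p(q)+\theta s_p(q+1)=s_p(t)$.

The interval $(l(J:z),l(J)]$ has the same right endpoint. Its length is
$e_{N-1}(J)$, which is at most $s_{N-1}(t)$ by Lemma~\ref{lem:green}. As $g_p$
is nondecreasing, its mean there is also at least $s_p(t)$. Applying
Lemma~\ref{lem:green} once more, we get
\begin{equation}\label{eq:step}
e_p(J)\,e_{N-1}(J)\leq s_p(t)\,e_{N-1}(J)\leq\int_{l(J:z)}^{l(J)}g_p.
\end{equation}
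The ideals $J=I:z^j$ are Borel-fixed. Summing \eqref{eq:step} over the proper
ones and using \eqref{eq:CN} proves the inequality. In the last case of the
lemma, \eqref{eq:m1} gives $e_1(I)=m_1<k=s_1(k)$, so \eqref{eq:step} is strict
for $J=I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Put $\tau=(1+g_1+\dots+g_{N-2})+g_{N-2}$. By \eqref{eq:TN} and
Lemmas~\ref{lem:integral} and~\ref{lem:gin}, every ideal $I$ satisfies
\begin{equation}\label{eq:tau}
T(I)\leq\int_0^{l(I)}\tau.
\end{equation}
By Pascal's rule, the value of $\tau$ on $\Lambda_d$ is
$s_{N-2}(d+1)+s_{N-2}(d)=s_{N-1}(d+1)-s_{N-1}(d-1)$. For $l=s_N(k)$, the
integral therefore telescopes:
\[
\int_0^l\tau=\sum_{d=1}^ks_{N-1}(d)\bigl(s_{N-1}(d+1)-s_{N-1}(d-1)\bigr)
=s_{N-1}(k+1)\,s_{N-1}(k).
\]
This is the right side of \eqref{eq:lower}. Hence
$T(I)\leq\int_0^l\tau=T(\Fm^k)$ for every $I$ of colength $l$. By
Lemma~\ref{lem:integral}, the inequality is strict for Borel-fixed
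$I\neq\Fm^k$.

Translates of $\Fm^k$ clearly attain equality. Conversely, suppose that $I$
does, and let $Q_1,\dots,Q_r$ be its primary components. The function $\tau$ is
nondecreasing, and it is strictly smaller on $(0,1]$ than on $(1,\infty)$. If
$r\geq2$, then \eqref{eq:tau} gives
\[
T(I)=\sum_iT(Q_i)\leq\sum_i\int_0^{l(Q_i)}\tau<\int_0^l\tau,
\]
a contradiction. So $I$ is $\Fm$-primary after a translation. If $I\neq\Fm^k$,
then $I\not\subset\Fm^k$, and Lemma~\ref{lem:gin} provides a Borel-fixed
$J\neq\Fm^k$ of colength $l$ with $T(I)\leq T(J)<T(\Fm^k)$. This is again a
contradiction, so $I=\Fm^k$.
\end{proof}

\end{document}
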